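\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{MP}{Manin--Peyre problem for toric complete intersections}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hh}{\mathsf h}
\newcommand{\Irr}{\mathcal I}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Forms in many variables on toric varieties]{Forms in many variables on toric varieties:\\ The Manin--Peyre conjecture for complete intersections}
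\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for smooth complete intersections of ample hypersurfaces in any smooth projective split toric variety over $\QQ$ whose primitive collections are large in terms of the number and the degrees of the equations. The main tool is a version of Birch's theorem for weighted homogeneous systems that is uniform in the shape of the box. It rests on a many-variable form of major-arcs rigidity, a phenomenon recently found in the study of multi-parameter ergodic averages.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and the main results}
By the work of Birch \cite{Bi}, Schmidt \cite{Schm}, and Browning and Heath-Brown \cite{BHB}, one can count the rational points of bounded height on every smooth complete intersection in projective space, once the dimension is large in terms of the degrees. This is one of the basic cases of the conjecture of Manin \cite{FMT} and Peyre \cite{Pe}. If projective space is replaced by a product of projective spaces, or by another toric variety, the problem acquires several parameters. One has to count in boxes whose sides have unrelated lengths, and there the usual Weyl inequality saves only a power of the shortest side. The purpose of this paper is to remove that obstacle.

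Let $X$ be a smooth projective split toric variety over $\QQ$, of Picard rank $t$, whose fan has $N$ rays. Its Cox ring is a polynomial ring in $N$ variables, graded by $\Pic X$. We collect the variables of equal class into blocks
\[
x=(x_1,\ldots,x_k)\in\Aff^{n_1}\times\cdots\times\Aff^{n_k}=\Aff^N,
\]
and we write $\varpi_i\in\Pic X$ for the class of the $i$-th block. A \emph{primitive collection} is a minimal set of rays not contained in a cone of the fan. Let $n(X)$ be the least size of a primitive collection. For example,
\[
n(\PP^{n-1})=n,\qquad n(\PP^{n_1-1}\times\cdots\times\PP^{n_k-1})=\min_i n_i.
\]
Let $\Irr\subset\Aff^N$ be the locus where all the variables of some primitive collection vanish. It has codimension $n(X)$. By \cite{Cox,Sa}, there is a torsor $\pi:\Aff^N\setminus\Irr\to X$, defined over $\ZZ$, under the torus $\GG:=\Hom(\Pic X,\GG_m)$. Every rational point of $X$ has exactly $2^t$ \emph{primitive} lifts, that is, lifts $x\in\ZZ^N$ lying outside $\Irr$ modulo every prime.

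Put $\mathfrak a:=\Hom(\Pic X,\RR)$, identified with $\RR^t$ through a basis of $\Pic X$. The dual of the effective cone is
\[
C^\vee:=\{b\in\mathfrak a:\langle b,\varpi_i\rangle\ge0\text{ for all }i\}.
\]
Fix a smooth map $\hh:\RR^N\setminus\Irr\to\mathfrak a$ with $\hh(\lambda x)=\hh(x)+\log|\lambda|$ for $\lambda\in\GG(\RR)$. This amounts to choosing smooth metrics on a basis of line bundles. For $y\in X(\QQ)$ let $\hh(y)$ be the value of $\hh$ at a primitive lift. The height of $y$ with respect to a class $\mathcal L$ is then $e^{\langle\hh(y),\mathcal L\rangle}$.

Let $P_1,\ldots,P_r\in\ZZ[x]$ be nonconstant and homogeneous of classes $D_1,\ldots,D_r$. They define a \emph{smooth complete intersection} $Y\subset X$ if their Jacobian matrix has rank $r$ at each common zero outside $\Irr$. We always assume that $Y$ meets the open torus of $X$. Its anticanonical class and anticanonical height are
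\[
\vartheta:=\sum_{i=1}^kn_i\varpi_i-\sum_{\nu=1}^rD_\nu,\qquad H(y):=e^{\langle\hh(y),\vartheta\rangle}.
\]
Let $\tau_v$ be the volume of $Y(\QQ_v)$ for Peyre's local measure \cite{Pe} attached to this height, and set
\begin{equation}\label{eq:constants}
\alpha(Y):=\frac1{(t-1)!}\int_{C^\vee}e^{-\langle b,\vartheta\rangle}db,\qquad
\tau(Y):=\tau_\infty\prod_p\Big(1-\frac1p\Big)^t\tau_p.
\end{equation}

\begin{MP}
Suppose that $n(X)$ is large in terms of the number and the degrees of the equations. Does every smooth complete intersection $Y\subset X$ of ample hypersurfaces have a dense open subset with $(\alpha(Y)\tau(Y)+o(1))B(\log B)^{t-1}$ rational points of height $H\le B$?
\end{MP}

Our main theorem gives an affirmative answer.

\begin{theorem}\label{thm:main}
For all $d,r\in\ZZ_+$ there is $n_0(d,r)$ with the following property. Let $n(X)\ge n_0(d,r)$, and let $D_1,\ldots,D_r$ be ample classes all of whose monomials have total degree at most $d$. Then every smooth complete intersection $Y\subset X$ of these classes has a dense Zariski open subset $Y^\circ$ such that, for every nonempty open $Y'\subseteq Y^\circ$ and every $B\ge3$,
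\begin{equation}\label{eq:manin}
\#\{y\in Y'(\QQ):H(y)\le B\}=\alpha(Y)\tau(Y)B(\log B)^{t-1}+O\big(B(\log B)^{t-2}\big).
\end{equation}
\end{theorem}

Theorem \ref{thm:main} will follow from a more precise statement, in which ampleness is not needed and all heights are controlled at once.

\begin{theorem}\label{thm:toric}
For all $d,k,r\in\ZZ_+$ there is $n_0(d,k,r)$ with the following property. Suppose that $X$ has $k$ blocks and $n(X)\ge n_0(d,k,r)$. Let $Y\subset X$ be a smooth complete intersection given by $r$ polynomials of total degree at most $d$. Then $Y$ is geometrically irreducible, and it has a dense open subset $Y^\circ$ such that the following statements hold for every nonempty open $Y'\subseteq Y^\circ$.
\begin{itemize}
\item[(i)] (Geometry.) Restriction identifies $\Pic X$ with $\Pic Y_{\overline\QQ}$, and it identifies the effective cones.
\item[(ii)] (Local-global principle.) The variety $Y$ satisfies the Hasse principle and weak approximation. The product $\tau(Y)$ converges absolutely, and it is positive if $Y$ has points everywhere locally.
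\item[(iii)] (Multi-height asymptotic.) Let $R\ge1$. Uniformly for $b\in C^\vee$ and convex $\mathcal D\subseteq[-R,R]^t$,
\begin{equation}\label{eq:multi}
\#\{y\in Y'(\QQ):\hh(y)\in b+\mathcal D\}=\tau(Y)\int_{b+\mathcal D}e^{\langle u,\vartheta\rangle}du
+O_R\bigg(\frac{e^{\langle b,\vartheta\rangle}}{(1+\min_i\langle b,\varpi_i\rangle)^2}\bigg).
\end{equation}
\item[(iv)] (Manin--Peyre asymptotic.) If $\vartheta$ lies in the interior of the effective cone, then \eqref{eq:manin} holds.
\end{itemize}
\end{theorem}

Let us comment on these two theorems.
\begin{enumerate}
\item[1.] By (i), the group $H^1(\QQ,\Pic Y_{\overline\QQ})$ is trivial. By (ii), the rational points are dense in the adelic points. Hence $\alpha(Y)\tau(Y)$ is exactly the constant predicted in \cite{Pe}.
\item[2.] Theorem \ref{thm:toric} covers smooth complete intersections of arbitrary multidegrees in $\PP^{n_1-1}\times\cdots\times\PP^{n_k-1}$ when $\min_in_i$ is large. No relation between the $n_i$ is required.
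\item[3.] There is no condition on the shape of the effective cone. Take any smooth projective split toric variety and replace each Cox variable by many copies of the same class. The result has the same Picard group, effective cone and ample cone, and $n(X)$ is as large as we please.
\item[4.] A closed subset has to be removed. The hypersurface $\sum_{j\le n}u_jv_j^2=0$ in $\PP^{n-1}\times\PP^{n-1}$ is smooth, and its fibre over $u=(1,0,\ldots,0)$ has $\gtrsim B^{(n-1)/(n-2)}$ points of height at most $B$.
\item[5.] One may take $n_0(d,k,r)=\rho_0+r$, with $\rho_0$ as in \eqref{eq:parameters}. This is far larger than the thresholds in the special cases treated earlier, and we have not tried to optimize it.
\end{enumerate}

\subsection{A short history of the problem}
\subsubsection{\textbf{Toric varieties}}
For $X$ itself the conjecture was proved by Batyrev and Tschinkel \cite{BT}. Salberger \cite{Sa} gave a proof through the torsor $\pi$ for split varieties with globally generated anticanonical bundle. Peyre \cite{Pe2} proposed counting with all heights at once, as in \eqref{eq:multi}. Bongiorno \cite{Bo1,Bo2} carried this out for toric varieties and showed how to recover the anticanonical count from it. We follow the same route.

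\subsubsection{\textbf{Subvarieties of toric varieties}}
Schindler \cite{Sc} treated smooth hypersurfaces, and suitable systems of equal bidegree, in a product of two projective spaces of large dimension. Mignot extended her method to trilinear hypersurfaces \cite{Mi1} and to hypersurfaces in certain toric varieties, of Picard rank two in \cite{Mi2} and of higher rank in \cite{Mi3}. Blomer and Br\"udern \cite{BB} handled diagonal multihomogeneous equations with any number of factors, and Kim and Wang \cite{KW} handled systems of them. Pieropan and Schindler developed a hyperbola method for toric varieties \cite{PS1} and applied it to several families of subvarieties \cite{PS2}, including linear and certain diagonal complete intersections.

These are the closest earlier results. To the best of our knowledge, general smooth complete intersections had not been treated even in products of projective spaces, nor general smooth hypersurfaces in the toric varieties of Remark 3.

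\subsubsection{\textbf{Lopsided boxes}}
The same obstacle appears in the representation of forms by forms. In Brandes's theorem \cite{Br1} the number of variables grows with the ratio of the logarithms of the sides. In \cite{Br2} she removed this dependence for pairs of vectors spanning a line on a hypersurface, by fixing the short vector and discarding a closed set.

In harmonic analysis, Hejna-\L y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{HKLMSW} met the obstacle in their solution of the multi-parameter Bellow--Furstenberg problem. They overcame it by what they call \emph{major-arcs rigidity}: if a frequency lies on the major arcs of the long variable for many values of the short variable, then it lies on the joint major arcs. Their idea is the starting point of this paper.

\subsection{Multi-parameter circle method: outline of the argument}\label{sec:outline}
Let $P=(P_1,\ldots,P_r)$ consist of nonconstant integer polynomials of total degree at most $d$ in blocks $x_1,\ldots,x_k$. We call $P$ \emph{weighted homogeneous} if each $P_\nu$ is homogeneous when the block $x_i$ has weight $a_i$, for some $a_1,\ldots,a_k\in\ZZ_+$. Let $V^*\subseteq\CC^N$ be the locus where the Jacobian matrix of $P$ has rank less than $r$.

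A vector $M\in[1,\infty)^k$ is \emph{admissible} if there are numbers $\Lambda_1,\ldots,\Lambda_r$ with
\[
P_\nu(M_1x_1,\ldots,M_kx_k)=\Lambda_\nu P_\nu(x),\qquad 1\le\nu\le r.
\]
For a multihomogeneous system every $M$ is admissible. We write $x/M:=(x_i/M_i)_i$, $\mu/\Lambda:=(\mu_\nu/\Lambda_\nu)_\nu$ and $\vol M:=\prod_iM_i^{n_i}$. Throughout the paper we use the parameters
\begin{equation}\label{eq:parameters}
\begin{gathered}
E:=6r(2d)^r,\qquad K:=2(r+2)E^{k+1},\qquad \kappa:=2^dK,\qquad \delta:=\frac1{2r+4},\\
\kappa':=k(d+1)^k\kappa,\qquad \rho_0:=2\big((k+1)\kappa'+k+r\big).
\end{gathered}
\end{equation}

For $L\ge1$, an \emph{$L$-weight} is a pair $(w,\chi)$ of the following kind. The function $w$ is smooth and supported in $[-1,1]^N$, and its derivatives of order $j$ are bounded by $L^j$ for $0\le j\le\kappa$. The function $\chi:\ZZ^N\to\CC$ is bounded by $1$ and periodic modulo some integer $q_0\le L$.

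\begin{theorem}\label{thm:box}
Let $P$ be weighted homogeneous with $\codim V^*\ge\rho_0$. Then there is a Zariski open set $U\subseteq\Aff^N\setminus V^*$, defined over $\QQ$ and invariant under scaling of each block, whose complement has codimension at least $\kappa$, with the following property. For every admissible $M$, every $\mu\in\ZZ^r$ and every $L$-weight $(w,\chi)$,
\begin{equation}\label{eq:box}
\sum_{\substack{x\in U\cap\ZZ^N\\P(x)=\mu}}w(x/M)\chi(x)
=\frac{\vol M}{\Lambda_1\cdots\Lambda_r}\Big(\sigma_\infty(w;\mu/\Lambda)\,\sigma_{\rm f}(\chi;\mu)+O\big(L^K(\min_iM_i)^{-\delta}\big)\Big).
\end{equation}
Here $\sigma_v(\,\cdot\,;\mu)$ is the Leray measure $|dx/dP|_v$ on $\{x\in U(\QQ_v):P(x)=\mu\}$, and $\sigma_{\rm f}$ is the product over all primes of the restrictions of $\sigma_p$ to $\ZZ_p^N$. The implied constant depends only on $P$, its division into blocks, and $d$.
\end{theorem}

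The uniformity in $M$ comes from a single estimate, inequality \eqref{eq:weyl} below. It bounds the exponential sum over $U$ by a large negative power of the height of the frequency, on the whole torus. Its proof has three ingredients.

\subsubsection{\textbf{Major-arcs rigidity}}
The argument of \cite[Section 7.1]{HKLMSW} inverts a Vandermonde matrix to obtain a rational approximation with a poor error. It then notes that the rational parts must cancel exactly, so that inequalities modulo $1$ become inequalities over $\RR$. Finally it uses these to improve the error. Lemma \ref{lem:rigid} runs the same three steps for families of multilinear maps in many variables, where the saving is an arbitrarily large power. It takes the place of Davenport's shrinking lemma, and it allows each variable to have its own length. Taking the rows of the matrix from different points is a device of Dietmann \cite{Di} and Schindler \cite{Sc2}.

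\subsubsection{\textbf{Freezing at a gap}}
As in \cite{Sc,Br2,HKLMSW}, we freeze the short variables. Which variables count as short is decided separately for each frequency, at a large gap among the $M_i$. The gap allows Weyl differencing to isolate one multidegree, although the equations need not be multihomogeneous. Equations of different sizes are treated in turn by passing to progressions, in the manner of \cite{Schm,BHB}.

\subsubsection{\textbf{The exceptional set}}
The set $U$ must guarantee that the system stays nondegenerate, and that the complement of $U$ stays small, whichever blocks are frozen. We construct it in Section \ref{sec:U} from the hypothesis on $V^*$ alone.

\section{Notation and preliminary tools}

\subsection{Conventions}
We write $\NN:=\{0,1,\ldots\}$, $[k]:=\{1,\ldots,k\}$, $\TT:=\RR/\ZZ$ and $e(z):=e^{2\pi iz}$. For a vector $x$, let $|x|$ be its maximum norm and $\|x\|$ its distance to the integer lattice in that norm. For a multidegree $\gamma$ we put $|\gamma|:=\sum_i\gamma_i$ and $M^\gamma:=\prod_iM_i^{\gamma_i}$. The symbol $\mathbb E$ denotes an average. The empty variety has codimension $\infty$.

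Constants in $O(\cdot)$ and $\lesssim$ may depend on $d$, $k$, $N$, $P$, $X$, $\hh$ and $Y'$. They never depend on $M$, $\mu$, the frequency or the weight. The exponents in \eqref{eq:parameters} do not depend on $N$.

\subsection{Lattice points}
\begin{lemma}\label{lem:count}
The following estimates hold, with constants depending only on $n$ and $D$.
\begin{itemize}
\item[(i)] Let $V\subseteq\CC^n$ be defined by polynomials of degree at most $D$, with $\codim V\ge c$. A box with sides $R_1,\ldots,R_n\ge R\ge1$ contains $O(R^{-c}R_1\cdots R_n)$ integer points of $V$.
\item[(ii)] Let $A$ be a real matrix with $n$ columns, and let $1\le R'\le R$. Then
\[
\#\{u\in\ZZ^n:|u|\le R',\ \|Au\|\le2\varepsilon\}\gtrsim(R'/R)^n\,\#\{u\in\ZZ^n:|u|\le R,\ \|Au\|\le\varepsilon\}.
\]
\item[(iii)] If $\Omega\subset\RR^n$ is a symmetric convex body and $0<\theta\le1$, then $\#(\theta\Omega\cap\ZZ^n)\gtrsim\theta^n\#(\Omega\cap\ZZ^n)$.
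\end{itemize}
\end{lemma}
\begin{proof}
For a cube, (i) is the standard bound obtained from B\'ezout's theorem by slicing; see \cite[Theorem 3.1]{Bro}. In general, cover the box by cubes of side $R$. For (ii), cover $[-R,R]^n$ by $O((R/R')^n)$ cubes of side $R'$, take the cube with the most solutions, and subtract one of its solutions from each of them. For (iii), do the same with $O(\theta^{-n})$ translates of $\frac\theta2\Omega$.
\end{proof}

\subsection{Neighborhoods of varieties}
Let $W\subset\Aff^N$ be closed, defined over $\QQ$, and of codimension at least $c$. For $0<\varepsilon\le1$ and $l\in\NN$, one has
\begin{equation}\label{eq:tubes}
\vol\{u\in[-1,1]^N:\operatorname{dist}(u,W(\RR))\le\varepsilon\}\lesssim_W\varepsilon^c,
\qquad
\vol\big(W(\ZZ_p)+p^l\ZZ_p^N\big)\lesssim_{W,p}p^{-lc}.
\end{equation}
The first bound is in \cite{Wo}, and the second in \cite[Section 3]{Se}.

\subsection{Dimension theory}
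We call a closed subset of $\CC^n$ a \emph{cone} if it is invariant under a scaling with positive weights. Every component of a cone contains the origin. Hence codimension is subadditive under intersection of nonempty cones.

We also need the generalized principal ideal theorem of Eisenbud and Evans \cite{EE}.

\begin{theorem}\label{thm:EE}
Let $(A,\mathfrak m)$ be a Noetherian local domain containing a field, and let $\mathcal M$ be a finitely generated $A$-module of rank $c$. For every $f\in\mathfrak m\mathcal M$, the ideal $\{\varphi(f):\varphi\in\Hom_A(\mathcal M,A)\}$ has height at most $c$.
\end{theorem}

\section{Construction of the exceptional set}\label{sec:U}

Let $P$ be as in Theorem \ref{thm:box}. For $I\subseteq[k]$ we write $x=(x_I,y)$, where $x_I=(x_i)_{i\in I}$ and $y=(y_i)_{i\notin I}$. For a polynomial $F$, let $F_\gamma$ be its part of multidegree $\gamma\in\NN^{[k]\setminus I}$ in $y$. Put
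\[
\Gamma_I:=\{\nu\in[r]:\text{every monomial of $P_\nu$ involves $y$}\}.
\]

A \emph{direction} is a pair $\iota=(\gamma,i)$ with $i\notin I$, $|\gamma|\le d$ and $\gamma_i\ge1$. There are at most $k(d+1)^k$ directions. Write $\gamma=e_i+e_{i_1}+\cdots+e_{i_s}$ in the standard basis, so that $s=|\gamma|-1$. For a fixed value of $x_I$, define
\begin{equation}\label{eq:Psi}
\Psi^\iota_\nu(h_1,\ldots,h_s):=\partial_{h_1}\cdots\partial_{h_s}\nabla_i(P_\nu)_\gamma(x_I,\cdot)\in\CC^{n_i}.
\end{equation}
Here $\nabla_i$ is the gradient in the block $i$, and $\partial_{h_l}$ is the derivative along $h_l\in\CC^{n_{i_l}}$ in the block $i_l$. The map $\Psi^\iota_\nu$ is multilinear and does not depend on $y$. If $s=0$ it is a single vector. We write $\lambda\cdot\Psi^\iota:=\sum_\nu\lambda_\nu\Psi^\iota_\nu$.

\begin{proposition}\label{prop:U}
There is an open set $U\subseteq\Aff^N$, defined over $\QQ$ and invariant under scaling of each block, with the following properties.
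\begin{itemize}
\item[(i)] The complement $W$ of $U$ contains $V^*$ and has codimension at least $\kappa$. Every point of $U$ has fewer than $\rho_0/2$ zero coordinates.
\item[(ii)] If $x\in U$ and $I\subsetneq[k]$, then $\{y:(x_I,y)\in W\}$ has codimension at least $\kappa$.
\item[(iii)] If $x\in U$, $I\subsetneq[k]$ and $0\ne\lambda\in\CC^{\Gamma_I}$, then $\{h:\lambda\cdot\Psi^\iota(h)=0\}$ has codimension at least $\kappa$ for some direction $\iota$.
\end{itemize}
\end{proposition}

\begin{proof}
The proof has three steps.

\smallskip\noindent\textbf{Step 1.} For $I\subsetneq[k]$ let
\[
\widetilde Z_I:=\{(x,[\lambda])\in\CC^N\times\PP(\CC^{\Gamma_I}):\nabla_y(\lambda\cdot P)_\gamma(x)=0\text{ for all }\gamma\}.
\]
Its projection $Z_I\subseteq\CC^N$ is closed. We claim that
\begin{equation}\label{eq:ZI}
\codim Z_I\ge\rho_0/2-r.
\end{equation}

Let $d_\nu$ be the weighted degree of $P_\nu$. The group $\CC^*$ acts on $\widetilde Z_I$ by $x_i\mapsto z^{a_i}x_i$ and $\lambda_\nu\mapsto z^{-d_\nu}\lambda_\nu$, and it preserves each irreducible component. Letting $z\to0$, we see that each component contains a point $(0,[\lambda])$. The dimension of that component is at most $r-1+N-c$, where $c$ is the codimension at the origin of the fibre of $\widetilde Z_I$ over $[\lambda]$. So it suffices to show that $2c\ge\rho_0$.

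Let $\mathfrak p\subset\CC[x]$ be the prime ideal of a component of this fibre which contains the origin and has codimension $c$. Let $\mathfrak m$ be the ideal of the origin, and put $F:=\lambda\cdot P$. Every monomial of $F$ involves $y$, so Euler's identity gives
\[
F=\sum_{\gamma\ne0}|\gamma|^{-1}\,y\cdot\nabla_yF_\gamma\in\mathfrak m\mathfrak p.
\]
The module $(\mathfrak p/\mathfrak p^2)_{\mathfrak m}$ over $A:=(\CC[x]/\mathfrak p)_{\mathfrak m}$ has rank $c$, because $\CC[x]_{\mathfrak p}$ is regular of dimension $c$. Each of the $N$ partial derivatives induces an $A$-linear map from this module to $A$. By Theorem \ref{thm:EE}, the partial derivatives of $F$ generate a proper ideal of $A$ of height at most $c$. Hence $\{\nabla F=0\}$ has codimension at most $2c$ in $\CC^N$. This set lies in $V^*$, and \eqref{eq:ZI} follows.

\smallskip\noindent\textbf{Step 2.} Take the union of $V^*$, of all the sets $Z_I$, and of the set of points with at least $\rho_0/2$ zero coordinates. Let $Z$ be the Zariski closure of its orbit under the group $(\CC^*)^k$ of block scalings. Then
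\[
\codim Z\ge\rho_0/2-r-k=(k+1)\kappa'.
\]
For $J\subseteq[k]$ let $Z(x_J)$ be the fibre of $Z$ over $x_J$, viewed in the space of the remaining blocks. Define
\begin{equation}\label{eq:U}
U:=\{x:\codim Z(x_J)\ge(k+1-|J|)\kappa'\text{ for every }J\subseteq[k]\}.
\end{equation}
The fibres are cones, so their dimension can be measured at the origin. It is therefore upper semicontinuous in $x_J$, and $U$ is open. The set $U$ is invariant under block scalings and under automorphisms of $\CC$, so it is defined over $\QQ$. The condition for $J=[k]$ says that $x\notin Z$.

Let $x\in U$ and $I\subsetneq[k]$. If $J\subseteq I$, then every point $(x_I,y)$ satisfies the condition for $J$ in \eqref{eq:U}. If $J\not\subseteq I$, let $A_J$ be the set of values of the blocks in $J\setminus I$ for which it fails. Suppose that $A_J$ is nonempty. Considering the part of $Z(x_{I\cap J})$ that lies over $A_J$, we find
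\[
(k+1-|I\cap J|)\kappa'\le\codim Z(x_{I\cap J})<\codim A_J+(k+1-|J|)\kappa'.
\]
Thus $\codim A_J>\kappa'$, which proves (ii). For $I=\emptyset$ this argument uses only the bound for $\codim Z$. It gives $\codim W\ge\kappa$, and (i) follows.

\smallskip\noindent\textbf{Step 3.} Let $x,I,\lambda$ be as in (iii), and put $F:=\lambda\cdot P$. The intersection of the cones
\[
\{y:\nabla_iF_\gamma(x_I,y)=0\}
\]
over all directions $(\gamma,i)$ lies in $Z(x_I)$, so it has codimension at least $\kappa'$. By subadditivity, the cone of some direction $\iota=(\gamma,i)$ has codimension at least $\kappa$.

If $s=0$, this says that $\lambda\cdot\Psi^\iota\ne0$, as required. If $s\ge1$, then
\[
\lambda\cdot\Psi^\iota(y_{i_1},\ldots,y_{i_s})=(\gamma-e_i)!\,\nabla_iF_\gamma(x_I,y).
\]
So our cone is the preimage of the cone $\{\lambda\cdot\Psi^\iota=0\}$ under a linear map. Taking such a preimage cannot increase the codimension. This proves (iii).
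\end{proof}

\section{Multi-parameter circle method: Proof of Theorem \ref{thm:box}}

\subsection{The key estimate}
Fix the set $U$ from Proposition \ref{prop:U}. For an admissible $M$, an $L$-weight $(w,\chi)$ and $\xi\in\TT^r$, let
\[
S(\xi):=\frac1{\vol M}\sum_{x\in U\cap\ZZ^N}w(x/M)\chi(x)e(\xi\cdot P(x)).
\]
Define the \emph{height} of the frequency $\xi$ by
\[
\mathcal H(\xi):=\min_{q\in\ZZ_+}\max\big(q,\Lambda_1\|q\xi_1\|,\ldots,\Lambda_r\|q\xi_r\|\big).
\]
In Section \ref{sec:weyl} we will prove that
\begin{equation}\label{eq:weyl}
|S(\xi)|\lesssim L^K\mathcal H(\xi)^{-2r-4}\qquad\text{for every }\xi\in\TT^r.
\end{equation}
For now we take \eqref{eq:weyl} for granted.

Put $\Pi:=\Lambda_1\cdots\Lambda_r$. For $Q\ge1$ the set $\{\mathcal H\le Q\}$ has measure at most $Q(2Q)^r/\Pi$. Summing dyadically, we obtain
\begin{equation}\label{eq:levels}
\int_{\mathcal H(\xi)\ge Q}\mathcal H(\xi)^{-r-2}d\xi\lesssim\frac1{Q\Pi}.
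\end{equation}
The left side of \eqref{eq:box} equals $\vol M\int_{\TT^r}S(\xi)e(-\xi\cdot\mu)d\xi$. If $w,\chi\ge0$, then $|S(\xi)|\le S(0)$. Taking the geometric mean of this bound and \eqref{eq:weyl}, and using \eqref{eq:levels} with $Q=1$, we get
\begin{equation}\label{eq:upper}
\sum_{\substack{x\in U\cap\ZZ^N\\P(x)=\mu}}w(x/M)\chi(x)\lesssim\frac{\vol M}{\Pi}\big(L^KS(0)\big)^{1/2}.
\end{equation}

\subsection{Local densities}
For a reduced fraction $a/q\in(\QQ/\ZZ)^r$ and $\beta\in\RR^r$, set
\[
G_\chi(a/q):=\mathbb E_{x\bmod qq_0}\,\chi(x)e(a\cdot P(x)/q),\qquad
\mathfrak m_w(\beta):=\int_{\RR^N}w(u)e(\beta\cdot P(u))du.
\]
Write $m:=\min_iM_i$. If $q\le Q$ and $|\beta|\le Q$, then
\begin{equation}\label{eq:approx}
S(a/q+\beta/\Lambda)=G_\chi(a/q)\mathfrak m_w(\beta)+O(L^2Q^2/m).
\end{equation}
Indeed, restoring the points of $W$ costs $O(1/m)$, by Lemma \ref{lem:count}(i). On each residue class modulo $qq_0$ we then have a Riemann sum, of mesh at most $QL/m$, for a function with Lipschitz constant $O(L+Q)$.

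Take $M_i=z^{a_i}$ and let $z\to\infty$. Then $\mathcal H(a/q+\beta/\Lambda)\to q\max(1,|\beta|)$. Apply \eqref{eq:weyl} and \eqref{eq:approx}, first with a fixed $w$ and $\beta=0$, and then with $\chi=1$ and $q=1$. This gives
\begin{equation}\label{eq:local}
|G_\chi(a/q)|\lesssim L^Kq^{-2r-4},\qquad|\mathfrak m_w(\beta)|\lesssim L^K(1+|\beta|)^{-2r-4}.
\end{equation}
Taking geometric means with the trivial bounds, we deduce
\begin{equation}\label{eq:localsum}
\sum_{a/q}|G_\chi(a/q)|\lesssim\big(L^K\,\mathbb E|\chi|\big)^{1/2},\qquad
\int_{\RR^r}|\mathfrak m_w(\beta)|d\beta\lesssim\big(L^K\|w\|_{L^1}\big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:leray}
For $\mu\in\RR^r$ in the first identity and $\mu\in\ZZ^r$ in the second, one has
\[
\int_{\RR^r}\mathfrak m_w(\beta)e(-\beta\cdot\mu)d\beta=\sigma_\infty(w;\mu),\qquad
\sum_{a/q}G_\chi(a/q)e(-a\cdot\mu/q)=\sigma_{\rm f}(\chi;\mu).
\]
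If $q_0$ is a power of $p$, then the terms with $q\in\{1,p,p^2,\ldots\}$ add up to $\sigma_p(\chi;\mu)$, where $\chi$ is viewed as a function on $\ZZ_p^N$. Moreover, $\sigma_p(\ZZ_p^N;\mu)=1+O(p^{-3})$.
\end{lemma}

\begin{proof}
The map $P$ is a submersion on $U$. If $w$ is supported in $U(\RR)$, then $\sigma_\infty(w;\cdot)$ is the continuous density of the image of $w\,du$ under $P$. The first identity is then Fourier inversion.

For general $w$ and large $J$, choose a smooth $\phi_J$ with values in $[0,1]$ which equals $1$ within distance $1/J$ of $W(\RR)$, vanishes beyond distance $3/J$, and has derivatives of order $j$ of size $O(J^j)$. By \eqref{eq:tubes} and \eqref{eq:localsum},
\[
\int_{\RR^r}|\mathfrak m_{w\phi_J}(\beta)|d\beta\lesssim_wJ^{(K-\kappa)/2}\longrightarrow0.
\]
Apply the identity to $w(1-\phi_J)$ and let $J\to\infty$. For $w\ge0$, Fatou's lemma shows that $\sigma_\infty(w;\mu)$ is finite. By weighted homogeneity, every bounded set then has finite Leray measure. Dominated convergence gives the identity for all $w$.

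Now let $q_0$ be a power of $p$. The terms with $q\mid p^j$ add up to
\[
p^{jr}\int_{\{x\in\ZZ_p^N:\ P(x)\equiv\mu\bmod p^j\}}\chi(x)\,dx.
\]
If $\chi$ vanishes on $W(\ZZ_p)$, this tends to $\sigma_p(\chi;\mu)$. The general case follows as before, with $J=p^l$ and with $\phi_J$ the indicator of $W(\ZZ_p)+p^l\ZZ_p^N$.

Taking $\chi=1$ and using \eqref{eq:local}, we get $\sigma_p(\ZZ_p^N;\mu)=1+O(p^{-3})$. Finally, the second identity holds for the indicator of a residue class by the Chinese remainder theorem and absolute convergence. It holds for all $\chi$ by linearity.
\end{proof}

\subsection{Conclusion of the proof}
If $m\le4$, then \eqref{eq:box} follows from \eqref{eq:weyl}, \eqref{eq:levels}, \eqref{eq:localsum} and Lemma \ref{lem:leray}. Otherwise put $Q:=m^\delta$. Since $\Lambda_\nu\ge m>2Q^3$, the arcs
\[
\{a/q+\beta/\Lambda:|\beta|\le Q\},\qquad q\le Q,
\]
are disjoint. They cover $\{\mathcal H\le Q\}$, and their total measure is $O(Q^{2r+1}/\Pi)$.

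By \eqref{eq:weyl} and \eqref{eq:levels}, the complement of these arcs contributes $O(L^K/(Q\Pi))$ to $\int S(\xi)e(-\xi\cdot\mu)d\xi$. On the arcs we insert \eqref{eq:approx}, at a cost of
\[
O\big(L^2Q^{2r+3}/(m\Pi)\big)=O\big(L^2/(Q\Pi)\big).
\]
The limiting argument that gave \eqref{eq:local} also gives
\[
|G_\chi(a/q)\mathfrak m_w(\beta)|\lesssim L^K\big(q(1+|\beta|)\big)^{-2r-4}.
\]
So we may extend the sum to all $q$ and the integral to all $\beta$, at a cost of $O(L^K/(Q\Pi))$. Lemma \ref{lem:leray} now yields \eqref{eq:box}.\qed

\section{Points of bounded height: Proof of Theorems \ref{thm:main} and \ref{thm:toric}}

Let $X$ and $Y$ be as in Theorem \ref{thm:toric}, with $n(X)\ge\rho_0+r$. Put $\widehat Y:=\{P=0\}\subset\Aff^N$.

\subsection{Geometry of the torsor}
An integer point in the interior of $C^\vee$ gives positive weights for which $P$ is weighted homogeneous. Thus $V^*$ and $\widehat Y$ are cones. Smoothness means that $V^*\cap\widehat Y\subseteq\Irr$, so
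\[
\codim V^*\ge n(X)-r\ge\rho_0.
\]
Hence Theorem \ref{thm:box} applies. For every $b\in C^\vee$, the vector $M_i=e^{\langle b,\varpi_i\rangle}$ is admissible, and
\begin{equation}\label{eq:scale}
\frac{\vol M}{\Lambda_1\cdots\Lambda_r}=e^{\langle b,\vartheta\rangle}.
\end{equation}

Over $\overline\QQ$, the scheme $\widehat Y$ is a connected complete intersection which is regular in codimension at most $3$. It is therefore normal and irreducible. Its local ring at the origin is factorial, by Grothendieck's theorem that such local complete intersections are factorial \cite[XI, 3.14]{SGA}. Its coordinate ring is positively graded, so that ring is factorial too, and its units are constant.

The set $\widehat Y\cap\Irr$ has codimension at least $2$ in $\widehat Y$. So the $\GG$-torsor $\widehat Y\setminus\Irr\to Y$ has trivial Picard group and only constant units. It follows that $\Pic Y_{\overline\QQ}$ is the character group $\Pic X$ of $\GG$, and that the sections of a class form the corresponding graded piece of the coordinate ring. No coordinate vanishes identically on $\widehat Y$, so the effective cone of $Y$ is generated by the $\varpi_i$. This proves Theorem \ref{thm:toric}(i).

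Let $Y^\circ$ be the image under $\pi$ of the set of points of $\widehat Y\cap U$ with no zero coordinate. It is open because $U$ is $\GG$-invariant, and it is nonempty because $\kappa>r$.

\subsection{Tamagawa measures}
From now on $\mu=0$, and we omit it from the notation. The Leray form is defined on all of $\widehat Y\setminus\Irr$, where the complement of $U$ is a null set.

We recall the comparison with Peyre's measures; see \cite{Sa}. Dividing the Leray form by the invariant form of $\GG$ gives a trivialization of the pullback of the canonical bundle of $Y$. The group $\GG$ acts on it through $\vartheta$; this is the adjunction isomorphism. Consequently, Peyre's measure on $Y(\RR)$ is the quotient of the invariant measure $e^{-\langle\hh,\vartheta\rangle}\sigma_\infty$ by the Haar measure $\prod_jd\lambda_j/|\lambda_j|$ of $\GG(\RR)$. Peyre's measure on $Y(\QQ_p)$ is the quotient by $\GG(\ZZ_p)$ of the restriction of $\sigma_p$ to the vectors of $\ZZ_p^N$ outside $\Irr$ modulo $p$.

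Let $\chi_p$ be the indicator of the condition $x\bmod p\in\Irr$. The group $\GG(\RR)$ has $2^t$ components, and $\GG(\ZZ_p)$ has volume $(1-1/p)^t$. Therefore
\begin{equation}\label{eq:tamagawa}
\sigma_\infty(f\circ\hh)=2^t\tau_\infty\int_{\mathfrak a}f(u)e^{\langle u,\vartheta\rangle}du,\qquad
\sigma_p(1-\chi_p)=(1-1/p)^t\tau_p.
\end{equation}
We have $\mathbb E\chi_p\lesssim p^{-\kappa}$. By \eqref{eq:localsum} with $L=p$ and Lemma \ref{lem:leray}, it follows that $\sigma_p(\chi_p)\lesssim p^{(K-\kappa)/2}\le p^{-3}$. Hence
\begin{equation}\label{eq:euler}
(1-1/p)^t\tau_p=1+O(p^{-3}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:toric}(ii)]
The assertions about $\tau(Y)$ follow from \eqref{eq:euler}. Suppose that $Y$ has points everywhere locally. Let $\Omega_v\subseteq Y(\QQ_v)$ be nonempty open sets at finitely many places, including $\infty$. After scaling, their preimages in $\widehat Y\setminus\Irr$ meet $\ZZ_p^N$ and $(-1,1)^N$ respectively. Choose a bump function $w\ge0$ and the indicator $\chi$ of a residue class, supported close to such points.

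Then $\sigma_\infty(w)\sigma_{\rm f}(\chi)>0$. Apply \eqref{eq:box} with $M_i=e^{\langle b,\varpi_i\rangle}$ and $b$ far inside $C^\vee$. It produces an integer solution $x$, and the point $\pi(x)=\pi(x/M)$ lies in every $\Omega_v$.
\end{proof}

\subsection{Proof of the multi-height asymptotic \eqref{eq:multi}}
Constants in this subsection may depend on $R$.

\smallskip\noindent\textbf{Step 1.} Since $X(\RR)$ is compact, the set $\{|\hh|\le R+2\}$ is a compact subset of $\RR^N\setminus\Irr$. Fix $b_0\in C^\vee$ such that $\{|\hh+b_0|\le R+2\}\subseteq[-\frac12,\frac12]^N$. Put
\[
M_i:=e^{\langle b+b_0,\varpi_i\rangle},\qquad \ell:=1+\min_i\langle b,\varpi_i\rangle,\qquad L:=e^{\delta\ell/(2K)},\qquad z:=\log_4L.
\]
Then $L^K(\min_iM_i)^{-\delta}\lesssim e^{-\delta\ell/2}$ and $\prod_{p\le z}p\le4^z=L$. Let $\chi:=\prod_{p\le z}(1-\chi_p)$. By Lemma \ref{lem:leray}, \eqref{eq:tamagawa} and \eqref{eq:euler},
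\[
\sigma_{\rm f}(\chi)=\prod_p(1-1/p)^t\tau_p+O(\ell^{-2}).
\]

\smallskip\noindent\textbf{Step 2.} Choose smooth functions $0\le f_-\le\mathbf 1_{\mathcal D}\le f_+\le1$ which agree outside the $2/L$-neighborhood of $\partial\mathcal D$ and have derivatives of order $j$ of size $O(L^j)$. By convexity, $\int(f_+-f_-)\lesssim1/L$.

Let $F$ be a homogeneous element of the Cox ring which vanishes on $\widehat Y\setminus\pi^{-1}(Y')$ but not on all of $\widehat Y$. Let $\phi:\RR\to[0,1]$ be smooth and supported in $[-1,1]$, with $\phi(0)=1$. Define
\[
w_+(u):=f_+(\hh(u)+b_0),\qquad w_-(u):=f_-(\hh(u)+b_0)\big(1-\phi(LF(u))\big),
\]
both extended by zero to $\Irr$. The pairs $(w_\pm,\chi)$ are bounded multiples of $L$-weights.

As $\widehat Y$ is geometrically irreducible, $F$ does not vanish identically on any nonempty open subset of the real analytic manifold $(\widehat Y\setminus\Irr)(\RR)$. By Weierstrass preparation, there is $c>0$ such that the part of $\{|\hh+b_0|\le R+2\}$ where $|F|\le1/L$ has $\sigma_\infty$-measure $O(L^{-c})$. Combining \eqref{eq:box}, \eqref{eq:scale} and \eqref{eq:tamagawa}, we obtain
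\begin{equation}\label{eq:sandwich}
\sum_{x\in\widehat Y\cap U\cap\ZZ^N}w_\pm(x/M)\chi(x)=2^t\tau(Y)\int_{b+\mathcal D}e^{\langle u,\vartheta\rangle}du+O\big(e^{\langle b,\vartheta\rangle}\ell^{-2}\big).
\end{equation}

\smallskip\noindent\textbf{Step 3.} It remains to remove the vectors that fail to be primitive at a prime $p>z$. Let $x\in U\cap\ZZ^N$ with $\chi_p(x)=1$. At least $n(X)$ coordinates of $x$ are divisible by $p$, and fewer than $\rho_0/2$ are zero. So at least $\kappa$ coordinates are \emph{nonzero} multiples of $p$. The box $|x_i|\le M_i$ therefore contains $O(p^{-\kappa}\vol M)$ such vectors, however large $p$ is.

Apply \eqref{eq:upper} with $p$ in place of $L$, the function $\chi_p$, and a fixed smooth majorant of $[-\frac12,\frac12]^N$. It shows that the solutions with $\chi_p(x)=1$ contribute $O(p^{-3}e^{\langle b,\vartheta\rangle})$ to \eqref{eq:sandwich}. The sum of these bounds over $p>z$ is $O(e^{\langle b,\vartheta\rangle}\ell^{-2})$.

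Hence \eqref{eq:sandwich} remains true for the sums over primitive $x$. These two sums bound $2^t$ times the left side of \eqref{eq:multi} from above and from below.\qed

\subsection{Proof of Theorem \ref{thm:toric}(iv)}
Since $\{\hh=0\}$ is compact, we have $|x_i|\lesssim e^{\langle\hh(x),\varpi_i\rangle}$. Primitive lifts of points of $Y'$ have no zero coordinate. So $\hh(Y'(\QQ))$ lies in a fixed translate of $C^\vee$. We can therefore fix $b_1,b_2\in\mathfrak a$ such that the union $\Omega$ of the disjoint cubes
\[
b-b_1+[0,1)^t,\qquad b\in C^\vee\cap\ZZ^t,
\]
contains $\hh(Y'(\QQ))$ and satisfies $C^\vee\subseteq\Omega\subseteq C^\vee-b_2$. Intersect each cube with the half-space $\langle u,\vartheta\rangle\le\log B$, and apply \eqref{eq:multi} to each nonempty intersection.

By homogeneity and \eqref{eq:constants},
\[
\int_{\{u\in C^\vee:\ \langle u,\vartheta\rangle\le\log B\}}e^{\langle u,\vartheta\rangle}du
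=\alpha(Y)\int_0^{\log B}s^{t-1}e^sds=\alpha(Y)B(\log B)^{t-1}+O\big(B(\log B)^{t-2}\big).
\]
By translation, the same asymptotic holds for $C^\vee-b_2$, and hence for $\Omega$. This gives the main term in \eqref{eq:manin}.

The total error is at most a constant multiple of
\[
\sum_{i=1}^k\ \sum_{\substack{b\in C^\vee\cap\ZZ^t\\ \langle b,\vartheta\rangle\le\log B+O(1)}}\frac{e^{\langle b,\vartheta\rangle}}{(1+\langle b,\varpi_i\rangle)^2}.
\]
Here $|b|\lesssim\langle b,\vartheta\rangle$, because $\vartheta$ is interior to the effective cone. If $\varpi_i$ and $\vartheta$ are linearly independent, each pair of values of the integers $\langle b,\varpi_i\rangle$ and $\langle b,\vartheta\rangle$ occurs $O((\log B)^{t-2})$ times. The inner sum is then $O(B(\log B)^{t-2})$. Otherwise $\varpi_i$ is a positive multiple of $\vartheta$, and the inner sum is $O(B(\log B)^{t-3})$.\qed

\subsection{Proof of Theorem \ref{thm:main}}
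We have to bound $k$ in terms of $d$, and to show that $\vartheta$ is interior to the effective cone.

Fix a maximal cone of the fan. The classes of the $t$ variables outside it form a basis of $\Pic X$. As $D_1$ is ample, the monomial of class $D_1$ in these variables involves each of them. Hence $t\le d$. This monomial is a vertex of the smooth polytope of $D_1$. For each remaining variable, the next lattice point on the corresponding edge is a monomial of class $D_1$ which is the product of that variable and a monomial in the $t$ basic variables. Comparing exponents, we see that every $\varpi_i$ lies in $[-d,d]^t$ in our basis. Thus $k\le(2d+1)^d$.

By Cramer's rule, each extremal ray of $C^\vee$ contains a nonzero integer vector $b$ of size $O_d(1)$ in the dual basis. In particular $\langle b,D_\nu\rangle=O_d(1)$. The rays of the fan whose classes pair positively with $b$ do not all lie in one cone, since otherwise $b$ would vanish on a basis of $\Pic X$. So they include a primitive collection, and
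\[
\langle b,\vartheta\rangle\ge n(X)-O_d(r)>0
\]
once $n(X)$ is large in terms of $d$ and $r$. Theorem \ref{thm:toric}(iv) now applies.\qed

\section{Major-arcs rigidity: Proof of inequality (\ref{eq:weyl})}\label{sec:weyl}

We return to the setting of Theorem \ref{thm:box}. Throughout this section $T_0$ denotes a sufficiently large constant.

\subsection{The rigidity lemma}
Let $\mathcal C$ be a nonempty set of at most $r$ indices $\nu$, and let $\iota$ run over a finite set. For each $\iota$ and $\nu\in\mathcal C$, let
\[
\Psi^\iota_\nu:\ZZ^{m_1}\times\cdots\times\ZZ^{m_s}\to\ZZ^{m_0}
\]
be multilinear, where $0\le s<d$ and $m_0,\ldots,m_s\le N$ may depend on $\iota$. If $s=0$, the domain consists of the empty tuple and empty products equal $1$. We call the family \emph{nondegenerate} if for every $0\ne\lambda\in\RR^{\mathcal C}$ there is $\iota$ such that the complex variety $\{\lambda\cdot\Psi^\iota=0\}$ has codimension at least $\kappa$.

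\begin{lemma}\label{lem:rigid}
Let $T\ge T_0$ and $\xi\in\RR^{\mathcal C}$. Suppose that the family is nondegenerate and that the coefficients of $\Psi^\iota_\nu$ are at most $T^{d-s}$ in modulus. Suppose that for each $\iota$ there are $R_1,\ldots,R_s\ge T$, with product $R_\iota$, and $0<\varepsilon_\iota\le T^{-3dr}$ such that
\begin{equation}\label{eq:many}
\#\{h:|h_l|\le R_l\text{ for }l\in[s],\ \|\xi\cdot\Psi^\iota(h)\|\le\varepsilon_\iota\}\ge T^{1-\kappa}\prod_{l=1}^sR_l^{m_l}.
\end{equation}
Then there is an integer $1\le q\le T^{2dr}$ with
\[
\|q\xi\|\le T^{3dr}\max_\iota\frac{\varepsilon_\iota}{R_\iota}.
\]
\end{lemma}

\begin{proof}
We begin with an observation that will be used twice. Suppose that for each $\iota$ we have a set $\mathcal E_\iota$ of $\gtrsim T^{1-\kappa}\prod_lT^{m_l}$ integer tuples with $|h|\le T$. Each $h\in\mathcal E_\iota$ and each coordinate $j$ give a row
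\[
\big(\Psi^\iota_\nu(h)_j\big)_{\nu\in\mathcal C}\in\ZZ^{\mathcal C},
\]
whose entries are $O(T^d)$. These rows span $\RR^{\mathcal C}$. Indeed, if some $\lambda\ne0$ were orthogonal to all of them, then $\mathcal E_\iota\subseteq\{\lambda\cdot\Psi^\iota=0\}$ for every $\iota$. For large $T$ this contradicts nondegeneracy and Lemma \ref{lem:count}(i). So some of the rows form a square matrix $A$ with
\begin{equation}\label{eq:matrix}
1\le|\det A|\lesssim T^{dr},\qquad|\operatorname{adj}A|\lesssim T^{d(r-1)}.
\end{equation}

\smallskip\noindent\textbf{Step 1.} We first find a rational approximation. Apply Lemma \ref{lem:count}(ii) to each variable in \eqref{eq:many} in turn. For any $R_l'\in[T,R_l]$ this gives
\begin{equation}\label{eq:smaller}
\#\{h:|h_l|\le R'_l,\ \|\xi\cdot\Psi^\iota(h)\|\le2^s\varepsilon_\iota\}\gtrsim T^{1-\kappa}\prod_l(R'_l)^{m_l}.
\end{equation}
Take $R'_l=T$ for all $l$ and $\iota$. The observation gives a matrix $A$ with $\|A\xi\|\lesssim T^{-3dr}$. Put $q:=|\det A|$ and multiply by the adjugate. By \eqref{eq:matrix},
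\begin{equation}\label{eq:weak}
q\lesssim T^{dr},\qquad q\xi=a+\beta,\qquad a\in\ZZ^{\mathcal C},\qquad|\beta|\lesssim T^{-2dr-d}.
\end{equation}
If $\beta=0$ we are done, so assume that $\beta\ne0$.

\smallskip\noindent\textbf{Step 2.} We now pass from $\TT$ to $\RR$. There is a constant $C_1$ with
\[
|\beta\cdot\Psi^\iota(h)|\le C_1T^{d-s}|\beta|\prod_l|h_l|.
\]
Put
\[
R'_\iota:=\min\big(R_\iota,(2C_1T^{d-s}|\beta|)^{-1}\big).
\]
By \eqref{eq:weak} we have $T^s\le R'_\iota\le R_\iota$. So we can choose $R'_l\in[T,R_l]$ with product $R'_\iota$. Every tuple counted in \eqref{eq:smaller} then satisfies $|\beta\cdot\Psi^\iota(h)|\le1/2$. Since $a\cdot\Psi^\iota(h)$ is an integer vector, it follows that
\begin{equation}\label{eq:real}
|\beta\cdot\Psi^\iota(h)|=\|q\xi\cdot\Psi^\iota(h)\|\le2^sq\varepsilon_\iota.
\end{equation}

\smallskip\noindent\textbf{Step 3.} Finally we improve the approximation. When the other variables are fixed, the conditions $|h_l|\le R'_l$ and $|\beta\cdot\Psi^\iota(h)|\le\eta$ define a symmetric convex body in $h_l$, for any $\eta>0$. Starting from \eqref{eq:smaller} and \eqref{eq:real}, apply Lemma \ref{lem:count}(iii) to each variable in turn, with $\theta=T/R'_l$. We obtain $\gtrsim T^{1-\kappa}\prod_lT^{m_l}$ tuples with $|h|\le T$ and
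\[
|\beta\cdot\Psi^\iota(h)|\le\frac{2^sq\varepsilon_\iota T^s}{R'_\iota}\lesssim qT^d\Big(\frac{\varepsilon_\iota}{R_\iota}+\varepsilon_\iota|\beta|\Big).
\]
Apply the observation to these tuples and invert the resulting matrix. By \eqref{eq:matrix} and \eqref{eq:weak},
\[
|\beta|\lesssim T^{2dr}\max_\iota\frac{\varepsilon_\iota}{R_\iota}+T^{-dr}|\beta|.
\]
For large $T$ the last term is absorbed into the left side, and the lemma follows.
\end{proof}

\subsection{Weyl's inequality with the short variables frozen}

\begin{proposition}\label{prop:frozen}
Let $M$ be admissible, let $(w,\chi)$ be an $L$-weight, and let $T\ge\max(L,T_0)$. Let $I\subsetneq[k]$, and suppose that
\[
M_i\le T\quad\text{for }i\in I,\qquad M_i\ge T^E\quad\text{for }i\notin I.
\]
Let $x_I$ be an integer vector with $|x_i|\le M_i$ which is the projection of a point of $U$. If
\begin{equation}\label{eq:large}
\Big|\sum_yw\big((x_I,y)/M\big)\chi(x_I,y)e\big(\xi\cdot P(x_I,y)\big)\Big|\ge T^{-K}\prod_{i\notin I}M_i^{n_i},
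\end{equation}
where $y$ runs over all integer vectors, then $\mathcal H(\xi)\le T^E$.
\end{proposition}

\begin{proof}
We sort the equations by size and treat the largest ones first.

\smallskip\noindent\textbf{Step 1.} By admissibility, every monomial of $P_\nu$ is multiplied by $\Lambda_\nu$ when the blocks are scaled by $M$. If $\Lambda_\nu\le T^d$, then $P_\nu$ does not involve $y$, and $\Lambda_\nu\|q\xi_\nu\|\le T^E$ for every $q$. We may ignore these indices. If $\Lambda_\nu>T^d$, then every monomial of $P_\nu$ involves $y$, so $\nu\in\Gamma_I$. Moreover,
\begin{equation}\label{eq:sizes}
T^{-d}\Lambda_\nu\le M^\gamma\le\Lambda_\nu\qquad\text{whenever }(P_\nu)_\gamma\ne0.
\end{equation}

List the indices with $\Lambda_\nu>T^d$ in order of decreasing $\Lambda_\nu$. Cut the list wherever the ratio of two consecutive values exceeds $T^d$. This gives at most $r$ \emph{clusters} $\mathcal C_1,\mathcal C_2,\ldots$. Within a cluster all ratios are at most $T^{d(r-1)}$. The clusters have the following property.
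\begin{itemize}
\item[$(*)$] Suppose that $(P_\nu)_\gamma\ne0$ and $(P_{\nu'})_{\gamma'}\ne0$, where $\nu\in\mathcal C_j$, $\nu'\in\mathcal C_{j'}$, $j'\ge j$, and $\gamma'\ge\gamma$ coordinatewise. Then $j'=j$ and $\gamma'=\gamma$.
\end{itemize}
Indeed, \eqref{eq:sizes} gives $\Lambda_{\nu'}\ge M^{\gamma'-\gamma}T^{-d}\Lambda_\nu$, which excludes $j'>j$. It then gives $M^{\gamma'-\gamma}\le T^{dr}<T^E$, so that $\gamma'=\gamma$.

Define $E_0:=2$ and $E_{j+1}:=2dE_j+4dr$. Then $E_j+4r\le(2d)^j(2+4r)$, so $E_j\le E$ for $j\le r$. We will show by induction on $j$ that, with $Q:=T^{E_j}$, there is a positive multiple $q$ of the period $q_0$ such that
\begin{equation}\label{eq:induction}
qT\le Q,\qquad\|q\xi_\nu\|\le Q/\Lambda_\nu\quad\text{for }\nu\in\mathcal C_1\cup\cdots\cup\mathcal C_j.
\end{equation}
For the last cluster this proves the proposition. For $j=0$ we take $q=q_0$. Assume now that \eqref{eq:induction} holds for $j$, and let $\mathcal C:=\mathcal C_{j+1}$.

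\smallskip\noindent\textbf{Step 2.} We pass to a progression on which the first $j$ clusters do not oscillate. For $i\notin I$ put $A_i:=M_i/Q$, so that $A_i\ge T$. Put $\vol A:=\prod_{i\notin I}A_i^{n_i}$. Let $f(y)$ be the summand in \eqref{eq:large}. Fix a smooth $\phi\ge0$ which is supported in $\{|u|\le1\}$ and equals $1$ on $\{|u|\le1/2\}$. Then
\[
\sum_yf(y)\sum_z\phi(z/A)=\sum_{y^0}\sum_z\phi(z/A)f(y^0+qz),
\]
and only vectors with $|y^0_i|\le2M_i$ contribute on the right. So for one such $y^0$ the inner sum has modulus $\gtrsim T^{-K}\vol A$.

For $\nu$ in the first $j$ clusters, write $\xi_\nu\in q^{-1}\ZZ+\beta_\nu$ with $|\beta_\nu|\Lambda_\nu\le Q/q$. The function $\chi$ is constant on the progression $y^0+qz$, and so are the phases coming from the rational parts of these $\xi_\nu$. With $z_i=A_iu_i$, admissibility gives
\[
\beta_\nu P_\nu(x_I,y^0+qz)=\beta_\nu\Lambda_\nu P_\nu\big((x_I,y^0)/M+(q/Q)(0,u)\big).
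\]
All derivatives of positive order of this expression are $O(1)$ on $|u|\le1$. Since $q/Q\le1/L$, the derivatives in $u$ of the factor $w$ are also $O(1)$, up to order $\kappa$. Hence
\begin{equation}\label{eq:localized}
\Big|\sum_z\Phi(z/A)e(g(z))\Big|\gtrsim T^{-K}\vol A,\qquad
g(z):=\sum_{j'>j}\sum_{\nu\in\mathcal C_{j'}}\xi_\nu P_\nu(x_I,y^0+qz),
\end{equation}
where $\Phi$ is supported in $\{|u|\le1\}$ and has $C^\kappa$ norm $O(1)$.

\smallskip\noindent\textbf{Step 3.} Let $\iota=(\gamma,i)$ be a direction such that $(P_\nu)_\gamma\ne0$ for some $\nu\in\mathcal C$. Write $\gamma=e_i+e_{i_1}+\cdots+e_{i_s}$ as in \eqref{eq:Psi}. We difference \eqref{eq:localized} once in each of the blocks $i_1,\ldots,i_s$, each time applying the Cauchy--Schwarz inequality in all the other variables. Since $2^sK\le\kappa/2$, this gives
\[
T^{-\kappa/2}\lesssim\mathbb E_{|h_l|\le2A_{i_l}}\Big|\frac1{\vol A}\sum_z\Phi_h(z/A)\,e\big(\Delta_{h_1}\cdots\Delta_{h_s}g(z)\big)\Big|.
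\]
Here $\Delta_{h_l}$ is the difference operator in the block $i_l$. The function $\Phi_h$ is a product of translates of $\Phi$ and $\overline\Phi$, and it obeys the same bounds as $\Phi$.

The operator $\nabla_i\Delta_{h_1}\cdots\Delta_{h_s}$ annihilates every monomial whose multidegree is not at least $\gamma$. By $(*)$, the monomials of $g$ of multidegree at least $\gamma$ add up to $q^{|\gamma|}\sum_{\nu\in\mathcal C}\xi_\nu(P_\nu)_\gamma(x_I,z)$. So the differenced phase is affine in $z_i$, with gradient $q^{|\gamma|}\xi_{\mathcal C}\cdot\Psi^\iota(h)$, where $\xi_{\mathcal C}:=(\xi_\nu)_{\nu\in\mathcal C}$. Summing by parts $\kappa$ times in one coordinate of $z_i$, we obtain
\[
T^{-\kappa/2}\lesssim\mathbb E_{|h_l|\le2A_{i_l}}\big(1+A_i\|q^{|\gamma|}\xi_{\mathcal C}\cdot\Psi^\iota(h)\|\big)^{-\kappa}.
\]
The tuples for which the norm exceeds $T/A_i$ contribute at most $T^{-\kappa}$. Hence the others form a proportion at least $T^{1-\kappa}$. For each of them,
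\[
\|q^d\xi_{\mathcal C}\cdot\Psi^\iota(h)\|\le q^dT/A_i\le Q^{d+1}/M_i=:\varepsilon_\iota.
\]
Thus \eqref{eq:many} holds for the frequency $q^d\xi_{\mathcal C}$, with $R_l=2A_{i_l}$.

\smallskip\noindent\textbf{Step 4.} We check the other hypotheses of Lemma \ref{lem:rigid}. The coefficients of $\Psi^\iota_\nu$ are integers of size $O(T^{d-s-1})$, since $|x_I|\le T$. We have $\varepsilon_\iota\le T^{-3dr}$, since $M_i\ge T^{E_{j+1}}=Q^{2d}T^{4dr}$. The family is nondegenerate by Proposition \ref{prop:U}(iii), because $\mathcal C\subseteq\Gamma_I$ and the directions omitted in Step 3 give only zero maps.

By \eqref{eq:sizes} and the definition of a cluster, for every direction in Step 3 and every $\nu\in\mathcal C$ we have
\[
\frac{\varepsilon_\iota}{R_\iota}\le\frac{Q^{d+1+s}}{M^\gamma}\le\frac{Q^{2d}T^{dr}}{\Lambda_\nu}.
\]
Lemma \ref{lem:rigid} therefore gives $1\le q'\le T^{2dr}$ with
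\[
\|q'q^d\xi_\nu\|\le Q^{2d}T^{4dr}/\Lambda_\nu=T^{E_{j+1}}/\Lambda_\nu\qquad\text{for }\nu\in\mathcal C.
\]
For $\nu$ in the earlier clusters, \eqref{eq:induction} gives
\[
\|q'q^d\xi_\nu\|\le q'q^{d-1}Q/\Lambda_\nu\le T^{E_{j+1}}/\Lambda_\nu.
\]
Also $q'q^dT\le T^{E_{j+1}}$. So \eqref{eq:induction} holds for $j+1$ with the denominator $q'q^d$, and the induction is complete.
\end{proof}

\subsection{Choice of the gap}

\begin{proof}[Proof of inequality \eqref{eq:weyl}]
Put $T_1:=\frac12\mathcal H(\xi)^{1/E^{k+1}}$. By \eqref{eq:parameters}, it suffices to show that
\[
|S(\xi)|\lesssim(L/T_1)^K.
\]
This is trivial if $T_1<\max(L,T_0)$, so assume the contrary.

The $k+1$ intervals $(T_1^{E^j},T_1^{E^{j+1}}]$, $0\le j\le k$, are disjoint. One of them, say $(T,T^E]$, contains none of the numbers $M_i$. Note that $T\ge T_1$ and $T^E<\mathcal H(\xi)$. Let $I:=\{i:M_i\le T\}$. If $I$ were all of $[k]$, then every $\Lambda_\nu$ would be at most $T^d$, and so would $\mathcal H(\xi)$. Hence $I\ne[k]$.

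Fix $x_I$ in the sum defining $S(\xi)$. If $x_I$ is not the projection of a point of $U$, it contributes nothing. Otherwise, by Proposition \ref{prop:U}(ii) and Lemma \ref{lem:count}(i), dropping the condition $(x_I,y)\in U$ changes the sum over $y$ by
\[
O\Big(T^{-E\kappa}\prod_{i\notin I}M_i^{n_i}\Big).
\]
Since $\mathcal H(\xi)>T^E$, Proposition \ref{prop:frozen} shows that the unrestricted sum over $y$ is at most $T^{-K}\prod_{i\notin I}M_i^{n_i}$ in modulus. Summing over the $O(\prod_{i\in I}M_i^{n_i})$ values of $x_I$, we obtain $|S(\xi)|\lesssim T^{-K}\le T_1^{-K}$.

This proves \eqref{eq:weyl}, and with it Theorems \ref{thm:box}, \ref{thm:toric} and \ref{thm:main}.
\end{proof}

\end{document}
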